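\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Ctp}{Ctp}
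\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\corank}{corank}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}

\title[Selmer groups and class groups in short intervals]{$2^{\infty}$-Selmer groups, $2^{\infty}$-class groups, and linear patterns in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve that has either no rational $2$-torsion, or full rational $2$-torsion and no rational cyclic subgroup of order four. We prove that the $2^{\infty}$-Selmer groups of the twists $E^{(d)}$, $d \le N$, follow Delaunay's distribution in almost all intervals whose length is a large power of $\log N$. Within such intervals, the groups met along any linear pattern of finite complexity are independent once the root numbers are given. The same holds for the $2^{\infty}$-class groups of imaginary quadratic fields.
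\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Descent on the curve $dy^2 = x^3 - x$ is driven by the prime factorization of $d$, so twists by additively related integers ought to behave independently. Here is one consequence of what we prove in this direction.

\begin{thm*}
Choose finite abelian $2$-groups $A_1, \dots, A_t$ and $\epsilon > 0$. There is a constant $C$ so that, for large $N$ and all but $\epsilon N$ integers $x \le N$, the interval $(x,\, x + (\log N)^C]$ contains an arithmetic progression of squarefree noncongruent numbers $d_1, \dots, d_t$ with
\[\Sha\big(d_jy^2 = x^3 - x\big)[2^{\infty}] \cong A_j \times A_j \quad\text{for all } j \le t.\]
\end{thm*}

The distribution of $2$-Selmer groups in this family was found by Heath-Brown \cite{HB}. Swinnerton-Dyer \cite{SD} and Kane \cite{Kane} extended his result to curves with full rational $2$-torsion and no rational cyclic subgroup of order four, and Smith \cite{Smi17} determined the distribution of the whole $2^{\infty}$-Selmer group for those curves. In \cite{SmiI, SmiII} he obtained the same distribution for curves with no rational $2$-torsion. We call a curve over $\QQ$ \emph{admissible} if it is of one of these two kinds. For the other curves, this distribution already fails for the $2$-Selmer group \cite[\S 1.1]{Smi25}. For every curve, $100\%$ of twists have $2^{\infty}$-Selmer corank at most one \cite{Smi25}; see \cite{BT, OAI} for the recent passage from this to Goldfeld's conjecture.

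These theorems average over all $d$ up to a bound. A property of $100\%$ of integers passes to almost all short intervals by Markov's inequality, but a distribution does not. For example, they leave open the possibility that, on a typical interval of length $\sqrt{N}$, the Selmer group is a function of the root number.

\begin{defn*}
Write $P^{\mathrm{Alt}}(j \,|\, n)$ for the proportion of alternating $n \times n$ matrices over $\FF$ of nullity $j$. If $G$ is the sum of a finite abelian $2$-group and at most one copy of $\QQ_2/\Z_2$, put $n_k = \dim 2^{k-1}(G[2^k])$ and
\[\mu(G) = \lim_{n \to \infty} P^{\mathrm{Alt}}(n_1 \,|\, 2n + n_1) \cdot \prod_{k \ge 1} P^{\mathrm{Alt}}(n_{k+1} \,|\, n_k).\]
This is the mass predicted in \cite{Del, BKLPR} among twists of root number $(-1)^{\corank G}$. We write $w(E)$ for the root number of $E$, and $[N]$ for the set of positive integers up to $N$.
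\end{defn*}

\begin{thm}
\label{thm:main}
Choose admissible curves $E_1, \dots, E_t$, groups $G_1, \dots, G_t$ as above, nonzero linear forms $L_1, \dots, L_t : \Z^D \to \Z$ of which no two are proportional, and $\epsilon > 0$. There is a constant $C$ with the following property. Suppose the positive integers $N, H, q$ satisfy
\[N \ge C, \qquad H \ge (\log N)^C, \qquad qH \le N.\]
Then there is a set $\mathscr{E}$ of at most $\epsilon N$ integers such that, for all $x_1, \dots, x_t \in [N] - \mathscr{E}$ and every convex $\Omega \subseteq [-H, H]^D$ on which the $L_j$ are positive, the integers $d_j = x_j + qL_j(\mathbf{n})$ satisfy
\begin{multline*}
\bigg|\, \#\big\{\mathbf{n} \in \Omega \cap \Z^D :\, \Sel^{2^{\infty}} E_j^{(d_j)} \cong G_j \text{ for all } j\big\} \\
- \prod_{j} \mu(G_j) \cdot \#\big\{\mathbf{n} \in \Omega \cap \Z^D :\, w\big(E_j^{(d_j)}\big) = (-1)^{\corank G_j} \text{ for all } j\big\} \bigg| \le \epsilon H^D.
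\end{multline*}
The estimate also holds for $d_j = L_j(\mathbf{n})$ and $H \ge C$. It remains true if both counts are restricted to those $\mathbf{n}$ for which every $d_j$ is squarefree.
\end{thm}

The curves need not be distinct, nor need the $x_j$. The case $t = 1$, $d_1 = n$ is the distribution theorem of \cite{Smi17, SmiI}. Other cases give analogues of the theorem of Matom\"aki and Radziwi{\l}{\l} \cite{MR} and of the averaged Chowla conjecture \cite{MRT}. To state them, put
\begin{equation}
\label{eq:F}
F_{E, G}(d) = \mathbf{1}\big[\Sel^{2^{\infty}} E^{(d)} \cong G\big] - \mu(G) \cdot \mathbf{1}\big[w(E^{(d)}) = (-1)^{\corank G}\big].
\end{equation}

\begin{cor}
\label{cor:main}
Take functions $F_j = F_{E_j, G_j}$ for $j \le t$, with $E_j$ admissible, and take $\epsilon > 0$. There is a constant $C$ so that the following hold for $N \ge C$, $(\log N)^C \le H \le N/C$, and $q \le N/(\log N)^C$.
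\begin{enumerate}
\item For all but $\epsilon N$ of the $x \in [N]$, we have $\big|\sum_{x < d \le x + H} F_1(d)\big| \le \epsilon H$.
\item For all but $\epsilon q$ classes $a$ mod $q$, we have $\big|\sum_{d \le N,\, d \equiv a \, (q)} F_1(d)\big| \le \epsilon N/q$.
\item For all but $\epsilon H$ of the $h \in [H]$, we have $\big|\sum_{d \le N} \prod_{j \le t} F_j(d + jh)\big| \le \epsilon N$.
\end{enumerate}
\end{cor}

The argument treats class groups at the same time.

\begin{thm}
\label{thm:class}
Theorem \ref{thm:main} and Corollary \ref{cor:main} remain true if, for some or all $j$, the Selmer group is replaced by $2\Cl \QQ(\sqrt{-d_j})[2^{\infty}]$, the group $G_j$ is finite, $\mu(G_j)$ is replaced by $|\mathrm{Aut}\, G_j|^{-1}\prod_{i \ge 1}(1 - 2^{-i})$, and the root number condition is dropped.
\end{thm}

Independence of $4$-ranks for pairs of fields related by multiplication rather than addition is studied in \cite{XZ}.

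All of these results follow from Theorem \ref{thm:gowers}, which says that $F_{E, G}$ has small Gowers norms of every order on almost all progressions of length $(\log N)^C$. See \cite{MRTTZ, Pil} for the corresponding problem for the Liouville function. We expect the results to hold as soon as $H \to \infty$, and Corollary \ref{cor:main} (3) to hold for each fixed $h$. We do not prove either statement. Our method compares twists by $mp$ and $mp'$ where $pp'$ is a square at every prime of $m$, and this forces $p$ and $p'$ to exceed a power of $\log N$.

By the Tur\'an--Kubilius inequality, it is enough to study the twists by $(m + h_1)P, \dots, (m + h_t)P$, where $P$ is a product of boundedly many primes of size $(\log N)^{O(1)}$. So we need a joint distribution theorem for a family that is far shorter than the conductors of the curves being twisted. The grids of \cite{Smi17, SmiI} are much too large for this.

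In Section \ref{sec:alg}, we write the Selmer group as the kernel of a matrix of Fox derivatives, in the spirit of the higher R\'edei matrices described in \cite{Mor}. We also give a short construction of Smith's governing expansions. Section \ref{sec:symb} uses the large sieve to show that the residue symbols involving $P$ are random for almost all $m$. Section \ref{sec:base} finds the joint law of the $2$-Selmer ranks by a moment computation modeled on \cite{HB, Kane}.

Section \ref{sec:high} handles the higher Cassels--Tate pairings. The idea of combining governing expansions, Ramsey theory and Hoeffding's inequality is Smith's \cite{Smi17}. The new points are that a Schur complement removes the primes of $m$ at the cost of only $(\log N)^{O(1)}$ colors, and that one extra prime absorbs all the quadratic conditions modulo $m$. After this, Chebotarev's theorem is needed only as an upper bound, in fields of bounded degree and small discriminant. Section \ref{sec:proofs} deduces the main theorems. From the earlier distribution theorems we use only that large $2$-Selmer ranks and $4$-class ranks are rare.

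\section{Algebraic tools}
\label{sec:alg}

Write $\chi_d$ for the $\FF$-valued character attached to $\sqrt{d}$, and put $e = \chi_{-1}$. For each place $v$ of $\QQ$, fix a decomposition group $G_v$. For odd $p$, fix $\sigma_p \in G_p$ generating tame inertia and a Frobenius element $\varphi_p \in G_p$ with $\chi_p(\varphi_p) = 0$. The \emph{class of $d$ at $v$} is its image in $\QQ_v^{\times}/\QQ_v^{\times 2}$.

\subsection{Selmer groups and their pairings}

On the \emph{Selmer side}, $W$ is $E[2^{\infty}]$ for an admissible curve $E$. On the \emph{class side}, $W$ is $\QQ_2/\Z_2$ with the action $(-1)^e$. Constants may always depend on $W$. For a positive integer $d$, take $W^d$ to be the twist of $W$ by $\chi_d$, with action $\rho_d$. Put
\[V = W[2], \qquad V^* = \Hom(V, \FF), \qquad K = \QQ(V), \qquad \Delta = \Gal(K/\QQ).\]
The group $\Delta$ is trivial, cyclic of order three, or $S_3$. We identify $V^*$ with $V$, using the Weil pairing on the Selmer side. A prime is \emph{split} if it splits completely in $K$.

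For $\gamma \in G_K$, put $a_d(\gamma) = (\rho_d(\gamma) - 1)/2 \in \End W$. As a map to $\End V$, this is the homomorphism $a_1 + \chi_d$. Put $a_d^* = a_d$ on the Selmer side and $a_d^* = \chi_d$ on the class side. Then
\begin{equation}
\label{eq:adj}
\langle a_d\xi, \eta\rangle + \langle \xi, a_d^*\eta\rangle = e \cdot \langle \xi, \eta\rangle \quad\text{for } \xi \in V,\ \eta \in V^*.
\end{equation}
On the Selmer side this says that $\det \rho_d$ is the cyclotomic character mod $4$.

Fix a finite set $S_0$ of places that contains $2$, $\infty$ and the ramified primes of $W$, and such that the primes above it generate $\Cl K$. We use three facts.
\begin{itemize}
\item[(H1)] Restriction $H^1(\QQ, V) \to \Hom(G_K, V)$ is injective.
\item[(H2)] An everywhere locally trivial class in $H^2(\QQ, V)$ is zero.
\item[(H3)] Given $\xi_p \in V^{\varphi_p}$ for $p \notin S_0$, almost all zero, some cocycle $c: G_{\QQ} \to V$ has $c(\sigma_p) = \xi_p$ for all $p \notin S_0$.
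\end{itemize}
The first holds because $H^1(\Delta, V) = 0$. It shows that a class that is trivial at $S_0$ and unramified elsewhere is zero, and the other two then follow from Poitou--Tate duality \cite[I.4.10]{Milne}.

Define $\cL_v(d) \subseteq H^1(G_v, W^d)$ as follows. On the Selmer side it is the Kummer image. On the class side it is the unramified subgroup if $v$ is finite and unramified in $F_d = \QQ(\sqrt{-d})$, and is zero otherwise. On both sides it is divisible and depends only on the class of $d$ at $v$. For $p \notin S_0$, it is the unramified subgroup if $v_p(d)$ is even, and is zero if $v_p(d)$ is odd; in the second case we call $p$ a \emph{prime of $d$}. Take $\Sel(d) \subseteq H^1(\QQ, W^d)$ to be the resulting Selmer group, and put
\[D_k(d) = 2^{k-1}\big(\Sel(d)[2^k]\big), \qquad n_k(d) = \dim D_k(d).\]

On the class side, $\Sel(d) \cong 2\Cl F_d[2^{\infty}]$. Indeed, since $W/2W = 0$, restriction to $F_d$ is injective both globally and at each nonsplit place. Every unramified character of $F_d$ is a restriction, as the Hilbert class field is generalized dihedral over $\QQ$. So $\Sel(d)$ is the group of $2$-power order characters of $\Cl F_d$ that kill the ramified primes, and these primes generate $\Cl F_d[2]$.

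Take $L_v(d)$ to be the preimage of $\cL_v(d)$ in $H^1(G_v, V)$. Take $\cS(d)$ and $\cS^*(d)$ to be the subgroups of $H^1(\QQ, V)$ defined by the $L_v(d)$ and by their orthogonal complements. These agree on the Selmer side. On the class side each $L_v(d)$ has order two. So, on both sides,
\begin{equation}
\label{eq:half}
\prod_{v \in \Sigma} |L_v(d)|^2 = \prod_{v \in \Sigma} |H^1(G_v, V)| \quad\text{for all finite } \Sigma \supseteq S_0,
\end{equation}
and Poitou--Tate duality gives $\dim \cS(d) = \dim \cS^*(d)$. If $K = \QQ$, the classes $a_d(\cdot)\xi \in \cS(d)$ and $a_d^*(\cdot)\xi \in \cS^*(d)$ are called \emph{torsion classes}. If $K \ne \QQ$, only zero is. Whenever $d$ has at least one prime in the above sense, $\cS(d)$ modulo torsion classes is $D_1(d)$. We assume this for the rest of the section.

If $p \notin S_0$ is split and $\beta$ is a bilinear form, then
\begin{equation}
\label{eq:cup}
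\inv_p(c \cup_{\beta} c') = \beta\big(c(\sigma_p), c'(\varphi_p)\big) + \beta\big(c(\varphi_p), c'(\sigma_p)\big) + e(\varphi_p)\beta\big(c(\sigma_p), c'(\sigma_p)\big).
\end{equation}
If $p$ is also a prime of $d$, the coboundary of $y \in W^d$ takes the values $-2y$ and $2a_d(\varphi_p)y$ at $\sigma_p$ and $\varphi_p$. So the local condition at $p$ is the vanishing of
\begin{equation}
\label{eq:row}
\lambda_p(c) = c(\varphi_p) + a_d(\varphi_p)c(\sigma_p).
\end{equation}
By \eqref{eq:adj} and \eqref{eq:cup}, the dual condition is the same with $a_d^*$, and
\begin{equation}
\label{eq:locpair}
\inv_p(c \cup c^*) = \langle \lambda_p(c), c^*(\sigma_p)\rangle \quad\text{for } c \in H^1(G_p, V),\ c^* \in L_p(d)^{\perp}.
\end{equation}

Take a cocycle $\psi$ with class in $\Sel(d)$. By divisibility, there are local cocycles $\psi_v^{\circ}$ with class in $\cL_v(d)$ and $2\psi_v^{\circ} = \psi$. By (H2), there is then a global cocycle $\psi'$ with $2\psi' = \psi$. For $c^* \in \cS^*(d)$, put
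\[\langle \psi, c^*\rangle_{CT} = \sum_v \inv_v\big((\psi' - \psi_v^{\circ}) \cup c^*\big).\]
This does not depend on the choices, and its left kernel is $2\Sel(d)$ by Poitou--Tate duality. On the Selmer side it is the Cassels--Tate pairing of $\psi$ with the image of $c^*$, and that pairing is alternating \cite[I.6]{Milne}.

The pairing kills torsion classes $c^*$. This is clear on the Selmer side. On the class side, take $d$ squarefree and $c^* = \chi_d$. Since $d$ is the norm of $\sqrt{-d}$, the pairing is the sum, over the places of $F_d$, of the local characters $\psi' - \psi_v^{\circ}$ evaluated at $\sqrt{-d}$. The terms from $\psi'$ sum to zero by reciprocity. The character $\psi_v^{\circ}$ is zero at ramified and infinite places. At the others it is unramified and $\sqrt{-d}$ is a unit.

Take $D_k^*(d)$ to be the annihilator of $\Sel(d)[2^{k-1}]$ in $\cS^*(d)$, modulo torsion classes. We obtain pairings
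\[\Ctp_k : D_k(d) \times D_k^*(d) \to \FF, \qquad (2^{k-1}\psi,\, c^*) \mapsto \langle \psi, c^*\rangle_{CT},\]
with kernels $D_{k+1}(d)$ and $D_{k+1}^*(d)$. Both spaces have dimension $n_k(d)$. On the Selmer side they are equal and $\Ctp_k$ is alternating. There we also have $(-1)^{n_k(d)} = w(E^{(d)})$ by \cite{Mon}, and this sign depends only on the classes of $d$ at $S_0$.

\subsection{Cocycles on words}
\label{ssec:words}

Fix $k \ge 1$ and a finite set $S \supseteq S_0$. Take $G_S$ to be the Galois group over $\QQ$ of the maximal pro-$2$ extension of $K$ unramified outside $S$. Fix a finite set $\mathscr{G}_0 \subset G_{\QQ}$ that generates $G_{S_0}$ topologically. By the Frattini argument, $\mathscr{G}_0$ and the $\sigma_p$ with $p \in S - S_0$ generate $G_S$. We call these elements the \emph{letters}.

The modules we use have order bounded in terms of $k$. Fix a finite quotient of $G_S$ through which all actions on such modules and all cocycles valued in them factor. For each element of this quotient, fix a word in the letters, without inverses, that represents it. The word for $\sigma_p$ is the letter itself.

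An \emph{assignment} is a function $c$ from the letters to a module $M$. It extends to words by
\begin{equation}
\label{eq:fox}
c(\tau_1 \cdots \tau_n) = \sum_{l \le n} \tau_1 \cdots \tau_{l-1} \cdot c(\tau_l).
\end{equation}
It comes from a cocycle if and only if it vanishes on all \emph{relators}, meaning the words that represent the identity. In this case we say that it \emph{is} a cocycle.

Consider the $V$-valued assignments with $c(\sigma_p) \in V^{\varphi_p}$ for all $p \in S - S_0$. By (H3), the cocycles have codimension at most $2|\mathscr{G}_0|$ among these. So we may fix a set $\cR$ of at most $2|\mathscr{G}_0|$ relators such that an assignment of this kind is a cocycle once it vanishes on $\cR$. Note that the bound on $|\cR|$ does not depend on $S$.

\begin{lem}
\label{lem:lift}
Take a submodule $M_0 \subseteq M$ isomorphic to a power of $V$, and take an $M$-valued assignment $c$ that vanishes on $\cR$ and is a cocycle modulo $M_0$. Suppose that, for each $v \in S$, this cocycle lifts to a cocycle $c_v : G_v \to M$, with $c_p(\sigma_p) = c(\sigma_p)$ for $p \in S - S_0$. Then $c$ is a cocycle.
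\end{lem}
\begin{proof}
At primes outside $S$ there are unramified local lifts. So (H2) gives a global lift $c'$, and by (H3) we may take it to be unramified outside $S$. It then factors through $G_S$. The assignment $c - c'$ is valued in $M_0$ and vanishes on $\cR$. Its value at $\sigma_p$ is that of the local cocycle $c_p - c'$, so is fixed by $\varphi_p$. Hence $c - c'$ is a cocycle.
\end{proof}

\subsection{A matrix for the Selmer group}

Suppose the primes of $d$ lie in $S$. Take $\mathscr{A}(d)$ to be the module of assignments valued in $W^d[2^{k+1}]$ that vanish at $\sigma_p$ unless $p$ is a prime of $d$. We define a map $\lambda$ from $\mathscr{A}(d)$ to a free $\Z/2^{k+1}$-module by listing its blocks of rows.
\begin{itemize}
\item For $\gamma \in \cR$, take $c(\gamma)$.
\item For $v \in S_0$, evaluate $c$ on a fixed finite set of topological generators of $G_v$. Reduce the result modulo the values of the local cocycles in $W^d[2^{k+1}]$ with class in $\cL_v(d)$, and embed the quotient in a free module of bounded rank.
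\item For a prime $p$ of $d$, the image of $y \mapsto (-2y, (\varphi_p - 1)y)$ in $W^d \oplus W^d$ is divisible, so it is the kernel of a surjection to $W$. Apply this surjection to $(c(\sigma_p), c(\varphi_p))$. For split $p$ we use \eqref{eq:row}.
\end{itemize}
The auxiliary choices at $v$ are made once for each class of $d$ at $v$. The numbers of rows and columns of $\lambda$ differ by $O(1)$.

\begin{prop}
\label{prop:matrix}
The kernel of $\lambda$ is the group of cocycles valued in $W^d[2^{k+1}]$ with class in $\Sel(d)$. For each $c^* \in \cS^*(d)$, there is a functional $\ell_{c^*}$ on the $2$-torsion of the target of $\lambda$ such that
\[\langle 2\psi, c^*\rangle_{CT} = \ell_{c^*}(\lambda\psi) \quad\text{for all } \psi \in \mathscr{A}(d) \text{ with } 2\lambda\psi = 0.\]
On the block of a split prime $p$ of $d$, it is $\langle\, \cdot\, , c^*(\sigma_p)\rangle$. It can be chosen in terms of $\lambda$ mod $2$, the local conditions, and the localizations of $c^*$.
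\end{prop}
\begin{proof}
Selmer cocycles lie in the kernel. Conversely, suppose $\lambda c = 0$. By induction on the order of $c$, we may assume that $2c$ is a cocycle. At $S_0$ and at the primes of $d$, the vanishing of $\lambda c$ provides local lifts as in Lemma \ref{lem:lift}, and elsewhere there are unramified lifts. So $c$ is a cocycle, and it satisfies the local conditions.

Take $\mathscr{H}$ to be the sum of the groups of cocycles $G_v \to V$ over $S_0$ and the primes of $d$. Applying the local rows defines a map $\iota$ from $\mathscr{H}$ to the target of $\lambda$, with zero in the rows of $\cR$. Suppose $\iota(h) = \lambda c$ with $2c = 0$. Then $c(\sigma_p) \in V^{\varphi_p}$ for all $p$ and $c$ vanishes on $\cR$, so $c$ is a cocycle. Also $h_v - c$ has class in $L_v(d)$. By reciprocity, $\sum_v \inv_v(h_v \cup c^*) = 0$. So there is a functional $\ell_{c^*}$ that kills $\lambda(\mathscr{A}(d)[2])$ and sends each $\iota(h)$ to $\sum_v \inv_v(h_v \cup c^*)$. Its form at split primes is given by \eqref{eq:locpair}.

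Finally, by (H3), the cocycle $\psi'$ used to define $\langle 2\psi, c^*\rangle_{CT}$ may be taken in $\mathscr{A}(d)$. The pairing is then $\ell_{c^*}(\lambda\psi')$, and $\psi - \psi'$ lies in $\mathscr{A}(d)[2]$.
\end{proof}

\subsection{Governing cocycles}

Take a tuple $x = (x_1, \dots, x_{k+1})$ of split primes in $S - S_0$, a subset $J \subseteq [k]$, and a word $\gamma = \tau_1 \cdots \tau_n$. With $\gamma_l = \tau_1 \cdots \tau_{l-1}$, define
\[\nu_J(\gamma; x) = \sum_{l :\, \tau_l = \sigma_{x_{k+1}}} \ \prod_{i \in J} \chi_{x_i}(\gamma_l) \cdot \gamma_l|_V \ \in\ \End V.\]
Fix $\xi \in V$ and $\xi^* \in V^*$ with $\langle \xi, \xi^*\rangle = 1$, and put $\nu(\gamma; x) = \langle \nu_{[k]}(\gamma; x)\xi, \xi^*\rangle$. This depends on the choice of word. On a suitable grid, however, it is a Frobenius symbol up to terms that omit a variable.

\begin{prop}
\label{prop:gov}
Take disjoint sets $Z_1, \dots, Z_{k+1}$, each of $n + 1$ split primes in $S - S_0$. Suppose the following are constant for $x \in \prod_i Z_i$:
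\begin{enumerate}
\item the classes of each $x_i$ at $S_0$, and $\chi_{x_i}(\varphi_{x_l})$ for $i \ne l$;
\item $\nu_J(\gamma; x)$ for $\gamma \in \cR$ and $J \subseteq [k]$;
\item $\nu_J(\varphi_{x_i}; x)$ for $J \subseteq [k]$ and $i \in [k] - J$.
\end{enumerate}
Choose a point $x^0$ of the grid and put $Z = \prod_i (Z_i - \{x_i^0\})$. Then there is a Galois extension $L/\QQ$ containing $K$, of degree $O_{k, n}(1)$ and unramified outside $S_0$ and the $Z_i$, and there is a map $\theta: \Gal(L/K) \to \FF^Z$, with the following properties.
\begin{itemize}
\item Every element of $\FF^Z$ has the same number of preimages under $\theta$.
\item Each element of $\Gal(L/K)$ has at most $2^{O_k(n^k)}$ conjugates in $\Gal(L/\QQ)$.
\item For $\gamma \in G_K$, the function $x \mapsto \nu(\gamma; x) - \theta(\gamma)(x)$ is a sum of $k+1$ functions, each independent of one coordinate.
\end{itemize}
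\end{prop}
\begin{proof}
Put $M = V \otimes \FF[u_1, \dots, u_k]/(u_1^2, \dots, u_k^2)$ and $\mathfrak{m} = (u_1, \dots, u_k)$. For $x \in Z$, take $M_x$ to be $M$ with the action on $V$ multiplied by $\prod_{i \le k}(1 + u_i\chi_{x_ix_i^0})$. Take $c_x$ to be the assignment equal to $\xi$ at $\sigma_{x_{k+1}}$ and $\sigma_{x^0_{k+1}}$ and zero at all other letters. By \eqref{eq:fox}, the coefficient of $\prod_{i \in J} u_i$ in $c_x(\gamma)$ is the sum of $\nu_J(\gamma; x')\xi$ over the $2^{|J| + 1}$ ways to choose $x'_i \in \{x_i, x_i^0\}$ for $i \in J \cup \{k+1\}$. So (2) shows that $c_x$ vanishes on $\cR$, and (3) shows that $c_x(\varphi_p) \in u_iM$ for $p \in \{x_i, x_i^0\}$ and $i \le k$.

We show that $c_x$ is a cocycle modulo $\mathfrak{m}^lM$ by induction on $l$, using Lemma \ref{lem:lift}. The local lifts exist by (1), as follows.
\begin{itemize}
\item At $v \in S_0$, the characters $\chi_{x_ix_i^0}$ vanish, so the filtration of $M_x$ splits.
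\item At $p \in \{x_{k+1}, x^0_{k+1}\}$, the group $G_p$ acts trivially, so any values at $\sigma_p$ and $\varphi_p$ define a cocycle.
\item At $p \in \{x_i, x_i^0\}$ with $i \le k$, the same is true on $u_iM$, which contains $c_x(\sigma_p)$ and $c_x(\varphi_p)$.
\item At any other prime, we use an unramified lift.
\end{itemize}

Take $L$ to be the field cut out by all the $M_x$ and $c_x$. Take $\theta(\gamma)(x)$ to be the coefficient of $u_1 \cdots u_k$ in $c_x(\gamma)$, paired with $\xi^*$. The formula for the coefficients gives the third property.

If $h$ acts trivially on $M_x$, then so does $[g, h]$, and $c_x([g, h]) = (g - 1)c_x(h)$. So, for $y \in Z$, the element $\gamma_y = [\sigma_{y_1}, [\dots, [\sigma_{y_k}, \sigma_{y_{k+1}}]]]$ acts trivially on every $M_x$, and $c_x(\gamma_y)$ is $u_1 \cdots u_k\xi$ if $x = y$ and is zero otherwise. Multiplying by $\gamma_y$ thus changes $\theta$ exactly at $y$. This gives the first property.

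Finally, consider the subgroup of elements that act trivially on every $M_x$ and at which every $c_x$ lies in $\mathfrak{m}^kM$. It commutes with $\Gal(L/K)$. Each lower coefficient of $c_x$ depends on at most $k$ coordinates of $x$, so its index is $2^{O_k(n^k)}$. This gives the second property.
\end{proof}

\section{Equidistribution of symbols}
\label{sec:symb}

The following setup is used until Theorem \ref{thm:dilate}.

\begin{defn*}
Fix positive integers $t$ and $r$ and a number $A \ge 24$. A \emph{box} of height $N$ is a product $X_1 \times \dots \times X_r$, where $X_i$ is the set of split primes in $(T_i, (1 + r^{-2})T_i]$ and
\[T_1 \ge (\log N)^A, \qquad T_{i+1} \ge T_i^A, \qquad T_r \le N^{1/(2r)}.\]
Choose a box and distinct integers $h_1, \dots, h_t \in [0, N]$. For $m \in [N]$, put $m_j = m + h_j$, and take $\Sigma$ to consist of $S_0$ and the prime divisors of the $m_j$. Take $(p_1, \dots, p_r)$ to be a uniformly random point of the box, and put $P = p_1 \cdots p_r$.
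\end{defn*}

Terms $o(1)$ tend to zero as $N \to \infty$, uniformly in the box and the $h_j$. For all but $o(N)$ values of $m$ we have $|\Sigma| \le 2t\log\log N$. The primes of $\Sigma$ then form a negligible part of each $X_i$, and we discard them. For all but $o(N)$ values of $m$, we also have
\begin{equation}
\label{eq:sep}
m_jm_{j'} \text{ has odd valuation at some prime outside } S_0 \text{ whenever } j \ne j'.
\end{equation}
Indeed, outside $O(N/z)$ values of $m$, no $m_j$ is divisible by a square above $z^2$. A failure of \eqref{eq:sep} then leaves $O_z(1)$ possibilities for $m_j/m_{j'}$, each of which determines $m$. We consider only $m$ with both properties.

\subsection{The large sieve}

In this subsection, quadratic characters of $K$ take the values $\pm 1$, and $\cond \chi$ is the norm of the conductor. Write $\Xi(M)$ for the set of nontrivial ones that are unramified away from $S_0$ and $M$.

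\begin{lem}
\label{lem:sieve}
For each $B \ge 1$ there is an $A_0$ with the following property. Suppose $M \le N^B$ is a random positive integer such that $\omega(M) \le B\log\log N$ with probability $1 - o(1)$ and
\[\PP(d \mid M) \ll d^{-1/2} + N^{-1/2} \quad\text{for squarefree } d.\]
Take $(\log N)^{A_0} \le T \le N$, take $\mathscr{P}$ to be the set of primes of $K$ above the split primes in $(T, (1 + r^{-2})T]$, and take $f: \mathscr{P} \to [-1, 1]$. Then, with probability $1 - o(1)$,
\[\sum_{\chi \in \Xi(M)} \big|\EE_{\fp \in \mathscr{P}}\, \chi(\fp)\big|^2 = o(1) \quad\text{and}\quad \sum_{\substack{\chi \in \Xi(M) \\ \cond \chi > (\log T)^{24}}} \big|\EE_{\fp \in \mathscr{P}}\, f(\fp)\chi(\fp)\big|^2 = o(1).\]
\end{lem}
\begin{proof}
The Siegel--Walfisz theorem for $K$ \cite{Gol} handles $\cond \chi \le (\log T)^{24}$, so it suffices to prove the second estimate. There is a constant $c = c(K)$ such that
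\begin{equation}
\label{eq:ls}
\sum_{\cond \chi \le Q} \Big|\sum_{\mathrm{N}\mathfrak{a} \le Y} b_{\mathfrak{a}}\chi(\mathfrak{a})\Big|^2 \ll Y\sum |b_{\mathfrak{a}}|^2 \quad\text{for } Y \ge Q^c.
\end{equation}
This follows by duality from Landau's bound $Q^{O(1)}Y^{1 - \delta_K}$, with $\delta_K > 0$, for sums of nonprincipal ray class characters. Since $[K : \QQ] \le 6$, a character lies in $\Xi(M)$ with probability $\ll (\cond \chi)^{-1/12} + N^{-1/2}$, and only if $\cond \chi \ll N^{6B}$.

By \eqref{eq:ls}, the terms with $\cond \chi \le T^{1/c}$ have expected sum
\[\ll \frac{T}{|\mathscr{P}|}\big((\log T)^{-2} + N^{-1/2}\big) = o(1).\]
Call $\chi$ bad if $|\EE f\chi| > (\log N)^{-4B}$. As $|\Xi(M)| \ll 2^{6\omega(M)}$, the characters that are not bad contribute $o(1)$. For $T^{1/c} \le Q \ll N^{6B}$, put $l = \lceil c\log Q/\log T\rceil$ and apply \eqref{eq:ls} to the $l$-th power of $\EE f\chi$. The number of bad $\chi$ with $\cond \chi \le Q$ is then
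\[\ll \big(2Tl(\log N)^{8B}/|\mathscr{P}|\big)^l \le (\log N)^{10Bl} \le Q^{20Bc/A_0} \le Q^{1/(24B)}\]
if $A_0$ is large. Summing $Q^{1/(24B)}(Q^{-1/12} + N^{-1/2})$ over dyadic $Q$, we find that $\Xi(M)$ contains a bad character with $\cond \chi > T^{1/c}$ with probability $o(1)$.
\end{proof}

For $m$ uniform in $[N]$, the lemma applies to the product of $m_1 \cdots m_t$ with any of the $p_i$, with $B$ depending only on $t$. Indeed, a squarefree $d$ divides $m_1 \cdots m_t$ with probability at most $t^{\omega(d)}(1/d + 1/N)$, and divides $P$ with probability at most $d^{-2/3}$. From now on we assume that $A \ge A_0$.

\subsection{Symbols}

Take $\Gamma$ to be the Galois group over $K$ of the maximal multiquadratic extension of $K$ unramified outside $\Sigma$. It is dual to the group of $\Sigma$-units of $K$ modulo squares.

The $S_0$-units modulo squares embed in $\bigoplus_{w | S_0} K_w^{\times}/K_w^{\times 2}$ as their own annihilator. Fix a complement. Each prime $\fp$ of $K$ outside $S_0$ has a generator $\pi$ in the ring of $S_0$-integers, unique modulo squares, whose localization lies in this complement. If $\fp$ is outside $\Sigma$, Hilbert reciprocity shows that the localization of $\pi$ at $\Sigma$ is a linear function of the Frobenius of $\fp$ in $\Gamma$. For split $p$, the classes of $p$ at $\Sigma$ are also linear functions of this Frobenius.

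In this section and the next, we choose the decomposition groups at the primes of the box at random, so that the corresponding prime $\fp_i$ of $K$ above $p_i$ is uniformly distributed. Take $\pi_i$ to be its generator and $g_i \in \Gamma$ to be its Frobenius. Following \cite[\S 3]{SmiI}, define symbols
\[s_{li} = \sum_{\delta \in \Delta} \chi_{\delta\pi_l}(\varphi_{p_i}) \cdot \delta \ \in\ \FF[\Delta].\]
The symbol $s_{ii}$ depends only on $\fp_i$. Write $\dagger$ for the involution $\delta \mapsto \delta^{-1}$ of $\FF[\Delta]$ and $\varepsilon$ for the augmentation. For $l \ne i$, Hilbert reciprocity and the fact that $p_l/\mathrm{N}\pi_l$ is an $S_0$-unit give
\begin{equation}
\label{eq:recip}
s_{il} = s_{li}^{\dagger} + \cdots, \qquad \chi_{p_l}(\varphi_{p_i}) = \varepsilon(s_{li}) + \cdots,
\end{equation}
where the omitted terms depend only on $g_i$ and $g_l$. If $K = \QQ$, we choose the complement so that $\pi_i = p_i$. Then $s_{li} = \chi_{p_l}(\varphi_{p_i})$ and $s_{ii} = 0$.

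\begin{prop}
\label{prop:symb}
The following hold for all but $o(N)$ values of $m$, up to $o(1)$ in total variation.
\begin{enumerate}
\item The pairs $(g_i, s_{ii})$ and the symbols $s_{li}$ with $l < i$ are all independent, and the $g_i$ and these $s_{li}$ are uniform.
\item For each $i$, and for all but a proportion $o(1)$ of the choices of the $p_l$ with $l \ne i$, the tuple of classes of $p_i$ at $\Sigma$ and at these $p_l$ is uniform on the group of tuples attained by the other split primes.
\end{enumerate}
\end{prop}
\begin{proof}
By Parseval and Cauchy--Schwarz, the first estimate of Lemma \ref{lem:sieve} gives (2) and the uniformity of $g_i$. Now fix $\fp_1, \dots, \fp_{i-1}$. A character of the tuple $(g_i, (s_{li})_{l < i})$ that involves some $s_{li}$ is a character of $K$ ramified above $p_l$, so it has conductor above $T_1 \ge (\log T_i)^{24}$. Apply the second estimate with $f$ the indicator of each value of $s_{ii}$. This shows that $(s_{li})_{l < i}$ is nearly uniform and independent of $(g_i, s_{ii})$. Induction on $i$ gives (1).
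\end{proof}

For a product $P$ of distinct split primes outside $S_0$ and prime to $m$, take $Y(m, P)$ to be the group of classes in $H^1(\QQ, V)$ that are unramified at the primes dividing $P$ and lie in $L_v(mP)$ at all other places. It depends on $P$ only through its classes at $S_0$ and at the divisors of $m$. By \eqref{eq:half}, the analogous group for the dual conditions has the same dimension. Take $\vartheta_R(m)$ to be the relative density of split primes $p$ with $\dim Y(m, p) > R$.

\begin{lem}
\label{lem:tight}
We have $\lim_{R \to \infty} \limsup_{N \to \infty} N^{-1}\sum_{m \le N} \vartheta_R(m) = 0$.
\end{lem}
\begin{proof}
Passing to the classes that vanish at one prime gives
\[\dim Y(m, p) \le \dim \cS(mp) + 2, \qquad \dim Y(mp', p) \le \dim Y(m, pp') + 2.\]
The second inequality implies $\vartheta_{R+4}(mp') \le \vartheta_{R+2}(m)$ for split $p' \nmid m$. Let $T$ run over the powers of two between $(\log N)^{A_0}$ and $N^{1/5}$. Write $p \sim T$ for split $p$ in $(T, 2T]$, and put $\mathscr{L} = \sum_T\sum_{p \sim T} 1/p$, which tends to infinity. By the Tur\'an--Kubilius inequality, then Lemma \ref{lem:sieve} with $r = 1$ and $M$ uniform in $[N/T]$, and then Tur\'an--Kubilius again,
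\begin{align*}
\sum_{n \le N} \vartheta_{R+4}(n) &\le \frac{1}{\mathscr{L}}\sum_T\sum_{p' \sim T}\sum_{m \le N/T} \vartheta_{R+2}(m) + o(N) \\
&\le \frac{1}{\mathscr{L}}\sum_T\sum_{p \sim T}\sum_{m \le N/T} \mathbf{1}[\dim \cS(mp) > R] + o(N) \\
&\le \#\{d \le 2N : \dim \cS(d) > R\} + o(N).
\end{align*}
By \cite[Theorems 1.5 and 1.9]{SmiI}, the $2$-Selmer ranks of the twists of an admissible curve and the $4$-ranks of imaginary quadratic fields have limiting probability distributions. So the upper density of the last set tends to zero as $R \to \infty$.
\end{proof}

\section{The joint distribution of $2$-Selmer groups}
\label{sec:base}

On the Selmer side, write $P(j \,|\, n)$ for $P^{\mathrm{Alt}}(j \,|\, n)$. There are two \emph{initial laws}, the limits of $P(\,\cdot\, |\, n)$ along even and odd $n$. On the class side, $P(j \,|\, n)$ is the proportion of all $n \times n$ matrices over $\FF$ of nullity $j$, and the only initial law is its limit.

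A \emph{slot} is one of the groups $\cS(m_jP)$ or, on the class side, $\cS^*(m_jP)$. Given a finite list of slots, possibly with repetition, take $\VV$ to be the sum of one copy of $V$ for each entry. A tuple $c$ with one class in each entry has ramification vectors $x_i = c(\sigma_{p_i}) \in \VV$. Call $c$ \emph{independent} if, for each slot, its components in that slot are linearly independent modulo torsion classes. Call it \emph{rich} if each element of $\VV$ equals $x_i$ for at least $r/(4|\VV|)$ indices $i \le r/2$, and for at least as many $i > r/2$. Torsion classes have the same ramification at every $p_i$, so rich tuples are independent.

Call $P$ \emph{generic} if the tuple formed from bases of all the slots modulo torsion classes is rich. This does not depend on the bases.

\begin{prop}
\label{prop:base}
Given $t$ and $\epsilon > 0$, there are $R$ and $r_0$ so that the following holds for $r \ge r_0$, for large $N$, and for all but $\epsilon N$ values of $m$. With probability at least $1 - \epsilon$, $P$ is generic and every $n_1(m_jP)$ is at most $R$. The law of $(n_1(m_jP))_{j \le t}$ is within $\epsilon$ in total variation of a mixture of products of initial laws.
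\end{prop}

We may replace the true law of the symbols by one for which Proposition \ref{prop:symb} (1) is exact. By Chebotarev's theorem, we may do this so that the pairs $(g_i, s_{ii})$ still come from primes above distinct split primes outside $\Sigma$. We then condition on $g = g_1 + \dots + g_r$. This fixes the local conditions at $\Sigma$, the groups $Y(m_j, P)$, and the root numbers. By Lemma \ref{lem:tight}, we may assume that each $Y(m_j, P)$ has dimension at most some $R_0(t, \epsilon)$.

\begin{lem}
\label{lem:moments}
Fix a list of slots. The following hold as $r \to \infty$, uniformly in the data just described.
\begin{enumerate}
\item The expected number of independent tuples that are not rich tends to zero.
\item Suppose the list consists of $f_j$ copies of $\cS(m_jP)$ for each $j$. Then the expected number of rich tuples tends to $|\VV^{\Delta}|\prod_j 2^{f_j(f_j + 1)/2}$ on the Selmer side and to $|\VV|$ on the class side.
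\end{enumerate}
\end{lem}
\begin{proof}
For $\gamma \in \Gamma$, let $a(\gamma)$ act on $\VV$ by $a_{m_j}(\gamma)$ or $a^*_{m_j}(\gamma)$, according to the slot. Consider each summand as a module for $\Delta$ and these operators.

Each summand is absolutely simple. This is clear on the class side and for $\Delta = S_3$. In the other cases it is simple, since for $K = \QQ$ a stable line would give a rational cyclic subgroup of order four. Its endomorphism ring is not $\mathbb{F}_4$, since complex conjugation lies in $G_K$ and gives an idempotent operator of trace one. Different slots give nonisomorphic modules: for different $j$ use inertia at the prime in \eqref{eq:sep}, and for the same $j$ use complex conjugation.

\emph{The equations.} A class unramified outside $\Sigma$ and $P$ has the unique form
\[c = y + \sum_{i \le r} \mathrm{cor}_{K/\QQ}(\chi_{\pi_i} \cdot x_i),\]
where $x_i \in \VV$ and $y$ lies in the group $\mathscr{Y}$ of classes unramified outside $\Sigma$. Put $h = \sum_i g_i \otimes x_i \in \Gamma \otimes \VV$. The localization of $c$ in $\mathscr{H} = \bigoplus_{v \in \Sigma} H^1(G_v, \VV)$ is $\loc y + \jmath(h)$ for a linear map $\jmath$. For each $h$, the number of $y$ satisfying the conditions at $\Sigma$ is $O_{R_0}(1)$.

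The mean of this number over all $h$ is one. Indeed, $\mathscr{H}/\loc \mathscr{Y}$ is dual to the group of classes $y^* \in H^1(\QQ, \VV^*)$ unramified outside $\Sigma$, and $\jmath(\gamma \otimes x)$ pairs with $y^*$ to give $\langle x, y^*(\gamma)\rangle$. So $\jmath$ surjects onto this quotient by (H1). Both $\mathscr{Y}$ and the product of the local conditions have order $|\mathscr{H}|^{1/2}$, and the claim follows.

By \eqref{eq:row}, the condition at $p_i$ is the vanishing of
\[\lambda_i = y(g_i) + \big(a(g_i) + s_{ii}\big)x_i + \sum_{l \ne i} \big(s_{li}x_l + \chi_{p_l}(\varphi_{p_i})x_i\big).\]
We detect these conditions by the average of $(-1)^{\Theta}$ over $z \in (\VV^*)^r$, where $\Theta = \sum_i \langle \lambda_i, z_i\rangle$. Put $v_i = (x_i, z_i)$ and $Q(x, z) = \langle x, z\rangle$. By \eqref{eq:recip}, for $l < i$, the $\delta$-coordinate of $s_{li}$ appears in $\Theta$ with coefficient $Q(v_i + \delta v_l)$. So averaging over these symbols leaves only the $z$ with
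\begin{equation}
\label{eq:iso}
Q(v_i + \delta v_l) = 0 \quad\text{for all } \delta \in \Delta \text{ and } i \ne l.
\end{equation}
For such $z$, the value of $\Theta$ does not depend on those symbols.

For $r > |\VV|^2$, \eqref{eq:iso} extends to $i = l$. To see this, suppose $\delta$ has order three, so $1 + \delta + \delta^2 = 0$. Summing \eqref{eq:iso} over the powers of $\delta$ shows that $Q(v_i + \delta v_i) = Q(v_i)$ does not depend on $i$, and a repeated value among the $v_i$ shows that it is zero. If $\delta$ has order two, each coordinate of $v_i + \delta v_i$ lies on the line $V^{\delta}$, where the Weil pairing vanishes.

It follows that the affine span $\Lambda$ of all the $\delta v_i$ is a $\Delta$-stable coset of a subspace on which $Q$ vanishes. In particular $|\Lambda| \le |\VV|$. If $\Delta$ is nontrivial, $\Lambda$ contains zero.

\emph{Proof of (1).} There are $O(1)$ such cosets $\Lambda$, and each contributes at most an average over $(v_i) \in \Lambda^r$. In this average the $x_i$ are independent and uniform on the projection $U \subseteq \VV$ of $\Lambda$. If $U = \VV$, then $x$ is rich outside an event of exponentially small probability.

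Otherwise, $U$ is a coset of a proper $\Delta$-stable subspace $U_0$, and we may assume that each value in $U$ is taken at least $r/(2|U|)$ times. Modulo $U_0$, the equation $\lambda_i = 0$ reads
\begin{equation}
\label{eq:degen}
y(g_i) + a(g_i)x_i \in U_0,
\end{equation}
so we need only count the $y$ that satisfy this for all $i$.

Suppose $y(\gamma) + a(\gamma)\eta \in U_0$ for all $\gamma \in \Gamma$ and $\eta \in U$. Then $U_0$ is a proper submodule, so it is killed by a nonzero linear combination of the coordinates in a single slot. That combination of the components of $c$ is a torsion class, by (H1) if $K \ne \QQ$. So $c$ is not independent.

For independent $c$, there is thus an $\eta \in U$ such that $\gamma \mapsto y(\gamma) + a(\gamma)\eta$ is a nonzero homomorphism to $\VV/U_0$. Condition on the $g_i$ with $x_i \ne \eta$. This fixes $h$, and so leaves $O(1)$ choices of $y$. All but one of the remaining $g_i$ are independent and uniform, so \eqref{eq:degen} holds with probability at most $2^{1 - r/(2|U|)}$. Summing over $\eta$ proves (1).

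\emph{Proof of (2).} Fix a rich $x$. Then $\Lambda$ is the graph of an affine map, so the solutions of \eqref{eq:iso} are exactly
\[z_i = z_0 + \alpha(\,\cdot\,, x_i),\]
with $z_0 \in (\VV^*)^{\Delta}$ and $\alpha$ a $\Delta$-invariant alternating form on $\VV$. Suppose $c$ satisfies the conditions at $\Sigma$. To evaluate $\Theta$ we may assume that all the symbols come from actual primes. The term $z_0$ contributes zero, by \eqref{eq:locpair} and reciprocity against a torsion class.

On the Selmer side, there are quadratic forms on the groups $H^1(G_v, V)$ that refine the local pairings, vanish on the Kummer image of every twist, and sum to zero on global classes; see \cite[\S 4]{PR} and \cite[Lemma 5.2]{KMR}. At $p_i$, the form vanishes on $L_{p_i}(m_jP)$ and on the unramified classes. By \eqref{eq:locpair}, we find that
\begin{equation}
\label{eq:quad}
\sum_i \langle \lambda_{p_i}(c'), c'(\sigma_{p_i})\rangle = 0
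\end{equation}
for each class $c'$ that satisfies the conditions of $\cS(m_jP)$ away from $P$.

Write $\alpha_{uv}$ for the blocks of $\alpha$. The diagonal blocks are multiples of the Weil pairing on the Selmer side and are zero on the class side. By \eqref{eq:quad} they do not contribute to $\Theta$, so suppose they vanish. Then $\alpha = \beta + \beta^{\top}$ with $\beta = \sum_{u < v} \alpha_{uv}$. Reciprocity for $c \cup_{\beta} c$ and \eqref{eq:cup} give
\[\Theta = (\text{a function of } y \text{ and } h) + \sum_i\sum_{u < v} \Phi_{uv}(g_i; x_i),\]
\[\Phi_{uv}(\gamma; x) = \alpha_{uv}(a(\gamma)x^u, x^v) + \alpha_{uv}(x^u, a(\gamma)x^v) + e(\gamma)\alpha_{uv}(x^u, x^v),\]
where $x^u$ is the $u$-th component of $x$.

Suppose $\Phi_{uv}(\gamma; \eta + \eta') \ne 0$ with $\eta$ in the $u$-th summand and $\eta'$ in the $v$-th. Choose four indices at which $x_i$ is $0$, $\eta$, $\eta'$ and $\eta + \eta'$, and add $\gamma$ to these four $g_i$. This preserves $g$ and $h$ and changes $\Theta$. So such an $\alpha$ contributes zero on average.

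If every $\Phi_{uv}$ vanishes, then by \eqref{eq:adj} each $\alpha_{uv}$ defines a module map from one slot to the dual of another. On the class side this forces $\alpha = 0$. On the Selmer side, $\alpha$ is a sum over $j$ of the Weil pairing tensored with a symmetric $f_j \times f_j$ matrix. For these forms, \eqref{eq:quad} and its polarization give $\Theta = 0$.

Since $x$ is rich, $h$ is uniform, so the mean number of $y$ is one. Almost all $x \in \VV^r$ are rich, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
There are $|\VV^{\Delta}|$ tuples of torsion classes. So the expected number of tuples of injections $\FF^{f_j} \to D_1(m_jP)$ tends to $\prod_j 2^{f_j(f_j+1)/2}$ on the Selmer side and to $1$ on the class side. These are also the moments of a product of initial laws, as one sees by counting the linear conditions for $f_j$ independent vectors to lie in the kernel of a matrix.

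The moments determine the law; compare \cite{HB}. Take $t = 1$. On the Selmer side, the law is supported on one parity $\mathsf{p} \in \{0, 1\}$, and the mean of $2^{un}$ is $O(2^{u(u+1)/2})$. If two such laws differ by $(b_n)$, then $\sum_n b_nz^{(n - \mathsf{p})/2}$ is entire, vanishes at $4^u$ for all $u \ge 0$, and is $O(2^{u(u+1)/2})$ on $|z| = 4^u$. By Jensen's formula, a nonzero function with these zeros has maximum $\gg 2^{u(u+1)}$ there. On the class side, use $\sum_n b_nz^n$ on $|z| = 2^u$ and compare $2^{u^2/4}$ with $2^{u(u+1)/2}$. For general $t$, apply this argument to one variable at a time.

So the law given $g$ converges uniformly to a product of initial laws. Choose $R$ so that the initial laws have small mass above $R$. Applying Lemma \ref{lem:moments} (1) to the finitely many lists with at most $R$ copies of each slot then gives the claim on genericity.
\end{proof}

\section{Ramsey theory and the higher pairings}
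\label{sec:high}

We need a theorem of Erd\H{o}s \cite{Erd}, which also appears as \cite[Proposition 4.1]{Smi17}.

\begin{lem}
\label{lem:grid}
A subset of $X_1 \times \dots \times X_d$ of density $\beta$ contains a product $Z_1 \times \dots \times Z_d$ with every $|Z_i| = n$, provided that every $|X_i|$ exceeds $dn^2\beta^{-n^d}$.
\end{lem}
\begin{proof}
Choose $n$ points independently from each $X_i$. By Jensen's inequality in each coordinate, the product they span lies in the subset with probability at least $\beta^{n^d}$. Some point is repeated with probability at most $dn^2/\min |X_i|$.
\end{proof}

We also need the following consequence of \cite[Theorem 1.1]{TZ}. There is an absolute constant $c$ such that, if $L/\QQ$ is Galois of degree $n_L > 1$ and discriminant $D_L$, and $\mathscr{C}$ is a conjugacy class, then
\begin{equation}
\label{eq:cheb}
\#\{p \le T : \mathrm{Frob}_p \in \mathscr{C}\} \ll \frac{|\mathscr{C}|}{n_L} \cdot \frac{T}{\log T} \quad\text{for } T \ge (|D_L|n_L^{n_L})^c.
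\end{equation}

\begin{prop}
\label{prop:high}
Fix $t$, $k$, $R$, $\epsilon$ and $r \ge 4^{tR + 1}k$. If $A$ is large in terms of these and $N$ is large, the following holds for all but $o(N)$ values of $m$ and every choice of decomposition groups. Choose integers $n_{jl}$ with $n_{j1} \le R$, and write $\mathcal{E}_k$ for the event that $P$ is generic and $n_l(m_jP) = n_{jl}$ for all $j \le t$ and $l \le k$. Then
\[\Big|\PP(\mathcal{E}_{k+1}) - \PP(\mathcal{E}_k)\prod_j P(n_{j, k+1} \,|\, n_{jk})\Big| \le \epsilon.\]
\end{prop}

The proof takes the rest of this section. Implicit constants may depend on $t, k, R, r$, but not on $A$, $N$, or the grid size $n$ chosen below. Fix $m$ as in Proposition \ref{prop:symb} (2), and apply Section \ref{ssec:words} with $S$ the union of $\Sigma$ and the $X_i$.

\subsection{Choosing the variable indices}

We label $\sigma_{p_i}$ and $\varphi_{p_i}$ by the index $i$, so that assignments and matrices for different $P$ can be compared. The \emph{base data} of $P$ consist of the following.
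\begin{itemize}
\item The classes of each $p_i$ at $\Sigma$, the symbols $\chi_{p_l}(\varphi_{p_i})$, and the operators $a_1(\varphi_{p_i})$ on $V$.
\item The coefficients in \eqref{eq:fox}, for $V$-valued assignments, of the letters in $\mathscr{G}_0$ and of the $\sigma_p$ with $p \in \Sigma - S_0$ or $p \mid P$. These are recorded for the words in $\cR$, the generators of $G_v$ with $v \in S_0$, and the $\varphi_p$ with $p \in \Sigma - S_0$ or $p \mid P$.
\end{itemize}
For each twist $m_jP$, the base data determine $\lambda$ mod $2$, the cocycles representing $\cS$ and $\cS^*$, their localizations, and the functionals $\ell_{c^*}$.

On $\mathcal{E}_k$, choose cocycles $c_{ju}$ and $c^*_{jv}$ that give bases of $\cS(m_jP)$ and $\cS^*(m_jP)$ modulo torsion classes, so that the first $n_{jk}$ of them span $D_k$ and $D_k^*$. On the Selmer side take $c^*_{ju} = c_{ju}$. We make this choice as a function of the base data and the spaces $D_k$, $D_k^*$. The matrices of the pairings $\Ctp_k$ are given by their entries at the triples $(j, u, v)$ with $u, v \le n_{jk}$, where $u < v$ on the Selmer side. It suffices to show that these entries are nearly uniform. So we must show that
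\begin{equation}
\label{eq:char}
\mathbf{1}_{\mathcal{E}_k} \cdot \prod_{(j, u, v) \in \mathscr{T}} (-1)^{\Ctp_k(c_{ju},\, c^*_{jv})}
\end{equation}
has small mean for each nonempty set $\mathscr{T}$ of such triples.

Fix $(j_0, u_0, v_0) \in \mathscr{T}$. Since $P$ is generic, there are distinct indices
\[i_1, \dots, i_{k+1} \le r/2 < i_{k+2},\, i_{k+3}\]
at which all the basis cocycles are unramified, with two exceptions: $c_{j_0u_0}$ takes the value $\xi$ at the letter $i_{k+1}$, and $c^*_{j_0v_0}$ takes the value $\xi^*$ at the letter $i_{k+2}$. Use the first such tuple of indices in a fixed order. There are $O(1)$ tuples, so it suffices to bound the mean of the restriction $\Psi$ of \eqref{eq:char} to the $P$ that give one fixed tuple.

Fix the primes at the other indices, and add them to $\Sigma$ to form $\Sigma'$. Rename the variable primes $x_1, \dots, x_{k+3}$, and write
\[x = (x_1, \dots, x_{k+1}), \qquad b = x_{k+2}, \qquad b' = x_{k+3}.\]
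Write $\kappa(d)$ for the tuple of classes of $d$ at $\Sigma'$. By Proposition \ref{prop:symb} (2), we may assume that $\kappa(b')$ is within $o(1)$ of uniform on a group that contains every $\kappa(b)$. Then $b$ and $\kappa(bb')$ are nearly independent. So, discarding an event of probability $o(1)$, we may condition on a value of $\kappa(bb')$ for which the law of $b$ is within $o(1)$ of uniform. We write $\EE_{b, b'}$ for this conditional mean. It remains to bound $\EE_x\EE_{b, b'}\Psi$.

\subsection{Removing the fixed primes}

Fix $j$ and the value of $\kappa(x_1 \cdots x_{k+3})$. This fixes the local conditions of $d = m_jP$ at $\Sigma'$. Given $I \subseteq [k+3]$, say that a function of the variable primes has \emph{type $I$} if it is given in the form
\[\sum_{J \subseteq [k+3]} 2^{|J|}f_J,\]
where $f_J$ depends only on the $x_i$ with $i \in I \cup J$. A product of functions of types $I$ and $I'$ has type $I \cup I'$.

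Taking $\rho$ to be the action twisted by $m_j$ and the fixed primes, we have
\begin{equation}
\label{eq:expand}
\rho_d(\gamma) = \rho(\gamma)\prod_{i \le k+3}\big(1 - 2\chi_{x_i}(\gamma)\big),
\end{equation}
with $\chi_{x_i}$ valued in $\{0, 1\}$. Set aside the terms $a_d(\varphi_{x_i})$ that \eqref{eq:row} puts in the diagonal blocks of the variable primes. Then \eqref{eq:fox} and \eqref{eq:expand} show that each entry of $\lambda$ has type $I$, where $I$ is the set of the at most two variable indices to which its row and column belong.

In particular, the submatrix of fixed rows and fixed columns is constant mod $2$. Its nullity mod $2$ is at most $n_1(d) + 2 + 2(k+3)$, so we may assume it is $O(1)$, as $\Psi$ vanishes otherwise. Choose within it a maximal square submatrix $\lambda_{00}$ that is invertible mod $2$, and write
\[\lambda = \begin{pmatrix} \lambda_{00} & \lambda_{01} \\ \lambda_{10} & \lambda_{11}\end{pmatrix}, \qquad \Lambda = \lambda_{11} - \lambda_{10}\lambda_{00}^{-1}\lambda_{01}.\]
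The matrix $\Lambda$ has $O(1)$ rows and columns. By the geometric series, $\lambda_{00}^{-1}$ has type $\emptyset$. So the description of the entries of $\lambda$ by type also holds for $\Lambda$.

For a vector $y_1$, put $y = (-\lambda_{00}^{-1}\lambda_{01}y_1,\, y_1)$, so that $\lambda y = (0, \Lambda y_1)$. By Proposition \ref{prop:matrix}, for $l \le k$, the Selmer cocycles killed by $2^l$ are the vectors $2^{k+1-l}y$ with $\Lambda y_1 \equiv 0$ mod $2^l$, and
\begin{equation}
\label{eq:ctp}
\langle 2^{k+1-l}y, c^*\rangle_{CT} = \ell_{c^*}\big(0,\, 2^{k-l}\Lambda y_1\big).
\end{equation}
The cocycle $2^ky$ is determined by $y_1$ and the base data. Hence the spaces $D_l$ and $D_l^*$ for $l \le k$ are determined by the base data and $\Lambda$ mod $2^k$.

\subsection{The coloring}

Write $\mathsf{N} = \sum_J 2^{|J|}\mathsf{N}_J$ for the block of columns of $\lambda_{00}^{-1}\lambda_{01}$ belonging to $x_{k+1}$. It has type $\{k+1\}$. The \emph{color} of $x$ consists of the following.
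\begin{enumerate}
\item The part of the base data that involves neither $b$ nor $b'$. This determines $\kappa(x_1 \cdots x_{k+3})$, and hence the expansions above.
\item The quantities listed in Proposition \ref{prop:gov}.
\item For each $j$, the terms $f_J$ with $I \cup J = [k+1]$ in the entries of $\Lambda$.
\item For each $j$, the matrices $\mathsf{N}_J$ with $J \subseteq [k]$.
\end{enumerate}
None of this depends on $b$ or $b'$. The part of it that varies with $x$ takes $O(|\Sigma'|)$ bits to describe, so there are $(\log N)^{O(1)}$ colors.

Take a monochromatic grid $Z_1 \times \dots \times Z_{k+1}$ with $|Z_i| = n + 1$, and take $Z$, $L$, $\theta$ as in Proposition \ref{prop:gov}. Call a function on $Z$ \emph{thin} if it is determined by $O(1)$ functions, each taking $O(1)$ values and each independent of some coordinate. There are $2^{O(n^k)}$ thin functions from $Z$ to $\{0, \pm 1\}$.

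\begin{lem}
\label{lem:thin}
For each $(b, b')$, the function $x \mapsto \Psi(x, b, b')(-1)^{\theta(\varphi_b)(x)}$ is thin.
\end{lem}
\begin{proof}
The only base data that vary on $Z$ are the $O(1)$ entries that link one $x_i$ to $b$ or $b'$. So the base data are thin, and so are the terms $a_d(\varphi_{x_i})$ mod $2^{k+1}$.

Consider a term $2^{|J|}f_J$ in an entry of $\Lambda$ of type $I$. If $I \cup J$ does not contain $[k+1]$, it is thin. If $I \cup J = [k+1]$, it is constant by (3). Otherwise $|I \cup J| \ge k + 2$, so the term is zero unless $|I| = 2$, $|J| = k$ and $I \cap J = \emptyset$.

In the block with row $b$ and column $x_{k+1}$, this last case forces $J = [k]$. By \eqref{eq:expand}, the contribution of $\lambda_{11}$ to that term is $2^k\nu_{[k]}(\varphi_b; x)$. The other contribution is $2^k\sum_{J' \subseteq [k]} \mathsf{M}_{[k] - J'}\mathsf{N}_{J'}$, where $\mathsf{M}$ is the block of rows of $\lambda_{10}$ belonging to $b$. The $\mathsf{N}_{J'}$ are constant by (4), and the $\mathsf{M}_{[k] - J'}$ do not depend on $x_{k+1}$, so this sum is thin.

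We have shown that $\Lambda = \Lambda^{\flat} + 2^k\mathsf{E}$, where $\Lambda^{\flat}$ is thin, $\mathsf{E}$ is supported on the blocks joining two different variable primes, and
\[\mathsf{E}_{k+2,\, k+1} = \nu_{[k]}(\varphi_b; x).\]
In particular $\Lambda$ mod $2^k$ is thin. So the support of $\Psi$ is thin, as are the chosen bases and a choice of vectors $y_1$ with $\Lambda y_1 \equiv 0$ mod $2^k$ and $2^ky = c_{ju}$. By \eqref{eq:ctp} and the form of $\ell_{c^*}$ at split primes,
\[\Ctp_k(c_{ju}, c^*_{jv}) = \ell_{c^*_{jv}}(0, \Lambda^{\flat}y_1) + \sum_{i \ne i'} \big\langle \mathsf{E}_{i'i}\,c_{ju}(\sigma_{x_i}),\ c^*_{jv}(\sigma_{x_{i'}})\big\rangle.\]
The first term is thin. By the choice of indices, and since $u < v$ on the Selmer side, the second is $\nu(\varphi_b; x)$ for $(j, u, v) = (j_0, u_0, v_0)$ and is zero for all other triples. Finally, $\nu(\varphi_b; x) - \theta(\varphi_b)(x)$ is thin by Proposition \ref{prop:gov}.
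\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Take $\delta > 0$. Call $\theta_0 \in \FF^Z$ bad if $|\EE_{x \in Z}\, \Phi(x)(-1)^{\theta_0(x)}| > \delta$ for some thin $\Phi: Z \to \{0, \pm 1\}$. By Hoeffding's inequality, the proportion of bad $\theta_0$ is at most
\begin{equation}
\label{eq:bad}
2^{O(n^k)}\exp(-\delta^2n^{k+1}/2).
\end{equation}
By Proposition \ref{prop:gov}, a bound of the same form holds for the proportion of elements of $\Gal(L/\QQ)$ that are conjugate to an element of $\Gal(L/K)$ with bad image.

The field $L$ has degree $O_n(1)$. Outside $S_0$, it ramifies only at $O(n)$ primes, each at most $2T_{i_{k+2}}^{1/A}$. So $\log |D_L| = O_n(A^{-1}\log T_{i_{k+2}})$, and \eqref{eq:cheb} applies to $b$ once $A$ is large in terms of $n$. The proportion of $b$ for which $\theta(\varphi_b)$ is bad is then also of the form \eqref{eq:bad}. Fix $n$ so that it is at most $\delta$. For large $N$, Lemma \ref{lem:thin} gives
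\[\big|\EE_{x \in Z}\,\EE_{b, b'}\Psi\big| \le 3\delta.\]

So the set of $x$ with $\EE_{b, b'}\Psi > 3\delta$ contains no monochromatic grid of side $n + 1$. If it had density above $\delta$, one of its color classes would have density at least $\delta(\log N)^{-O(1)}$. Since $|X_i| \ge (\log N)^{A - 2}$, this contradicts Lemma \ref{lem:grid} for large $A$. The same applies to $-\Psi$, so $|\EE_x\EE_{b, b'}\Psi| \le 4\delta$. As $\delta$ was arbitrary, the proposition follows.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

Take $F$ to be the function \eqref{eq:F} or its analogue on the class side.

\begin{thm}
\label{thm:dilate}
Given $t$ and $\epsilon > 0$, suppose $r$ is large, $A$ is large in terms of $r$, and $N$ is large. Then, for every box of height $N$ and all distinct $h_1, \dots, h_t \in [0, N]$,
\[\sum_{m \le N} \Big|\EE_P \prod_{j \le t} F\big((m + h_j)P\big)\Big| \le \epsilon N.\]
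\end{thm}
\begin{proof}
Choose $k$ so that $2^{k-1}G$ is divisible. Then $F(d)$ is a function of $n_1(d), \dots, n_k(d)$, since the sequence $n_l(d)$ is constant once it reaches $0$ or, on the Selmer side, $1$. This function has mean zero for the Markov chain with transition probabilities $P(j \,|\, n)$ started from any initial law. On the Selmer side this is the definition of $\mu$. On the class side, the chain describes the cokernel of a large Haar random matrix over $\Z_2$, whose law is the Cohen--Lenstra measure \cite{FW}.

Apply Proposition \ref{prop:base}, and apply Proposition \ref{prop:high} at the levels $1, \dots, k-1$, averaged over the choice of decomposition groups. For most $m$, the joint law of the $n_l(m_jP)$ is then close to a mixture of laws of $t$ independent chains of this kind. Under each such law the product has mean zero.
\end{proof}

For $s \ge 2$ and a finitely supported $f: \Z \to \mathbb{R}$, put
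\[U_s(f) = \sum_{n \in \Z}\ \sum_{h \in \Z^s}\ \prod_{\omega \in \{0, 1\}^s} f(n + \omega \cdot h).\]
This is the $2^s$-th power of the unnormalized Gowers norm, so it is nonnegative.

\begin{thm}
\label{thm:gowers}
Given $s \ge 2$ and $\epsilon > 0$, there is a constant $C$ so that, for $N \ge C$, $H \ge (\log N)^C$ and $qH \le N$, the functions $f_x(n) = F(x + qn)\mathbf{1}_{[H]}(n)$ satisfy
\[\sum_{x \le N} U_s(f_x) \le \epsilon NH^{s+1}.\]
The same holds if $F$ is multiplied by the indicator of the squarefree integers.
\end{thm}
\begin{proof}
Replace $F$ by zero outside $[2N]$ and extend the sum to all $x \in \Z$. This can only increase it, and there are $O(N)$ nonzero terms. Take $\delta > 0$, and take $r > 1/\delta$ and $A$ so that Theorem \ref{thm:dilate} holds with $t = 2^s$ and error $\delta$.

For $i \le r$, put $Y_i = (\log N)^{A^{2i - 1}}$. Take $I_i$ to be the set of split primes in $(Y_i, Y_i^A]$, with the upper end lowered slightly so that this interval is a union of intervals $(T, (1 + r^{-2})T]$. Then $\mathscr{L}_i = \sum_{p \in I_i} 1/p \gg \log A$. Put
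\[\mathsf{w}(d) = \prod_{i \le r} \frac{\#\{p \in I_i : p \mid d\}}{\mathscr{L}_i}.\]
Expanding the square gives $\sum_{d \le 2N}(\mathsf{w}(d) - 1)^2 \ll_r N/\log A$. Increasing $A$, we may assume that $\sum_{d \le 2N}|\mathsf{w}(d) - 1| \le \delta N$. Take $C > rA^{2r} + 1$, so that $H/P \to \infty$ for all products $P = p_1 \cdots p_r$ with $p_i \in I_i$.

Write $U_s(f_x) = \sum_n f_x(n)\mathscr{D}_x(n)$, where $\mathscr{D}_x(n) \ll H^s$ is the sum over $h$ of the factors with $\omega \ne 0$. Inserting the weight $\mathsf{w}(x + qn)$ gives
\[\sum_x U_s(f_x) = \frac{1}{\mathscr{L}_1 \cdots \mathscr{L}_r}\sum_P\sum_x\sum_n f_{x, P}(n)\mathscr{D}_x(n) + O(\delta NH^{s+1}),\]
where $f_{x, P}$ is the restriction of $f_x$ to the $n$ with $P \mid x + qn$. As $q$ has $O(\log N)$ prime factors, the $P$ that are not prime to $q$ contribute $o(NH^{s+1})$.

For the other $P$, the function $f_{x, P}$ is supported on one class mod $P$. Split $h$ into its $P^s$ classes mod $P$, and apply the Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{GT} to each. This gives
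\[\sum_n f_{x, P}(n)\mathscr{D}_x(n) \ll \frac{H^{s+1}}{P}\left(\frac{U_s(f_{x, P})}{(H/P)^{s+1}}\right)^{1/2^s}.\]
Writing $x + qn = Pm$, we also find that $N^{-1}(P/H)^{s+1}\sum_x U_s(f_{x, P})$ equals
\[\mathscr{U}(P) = \Big(\frac{P}{H}\Big)^s\sum_{h \in \Z^s} \max\Big(0,\, 1 - \frac{P\|h\|_1}{H}\Big) \cdot \frac{P}{N}\sum_m\prod_{\omega} F\big(P(m + q\,\omega \cdot h)\big).\]
This formula defines a bounded function of all $P$. By H\"older's inequality, it suffices to show that its mean is $O(\delta)$ when $P$ is weighted by $1/P$.

Split $\prod_i I_i$ into products of the short intervals above. On one such product, $P = (1 + O(1/r))P_0$ with $P_0 = T_1 \cdots T_r$. At a cost of $O(1/r)$, we may use uniform weights and replace $P$ by $P_0$ in the coefficients and in the range of $m$. The product is a box of height $2N/P_0$. All but a proportion $o(1)$ of the $h$ have distinct values $\omega \cdot h$, and the shifts $q\,\omega \cdot h$ lie in an interval of length $N/P_0$. So Theorem \ref{thm:dilate} bounds the mean of $\mathscr{U}(P)$ by $O(\delta)$, as required.

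For the last claim, note that the indicator of the integers not divisible by $p^2$ for any $p \le z$ is a combination of $O_z(1)$ additive characters. Multiplying by a character preserves Gowers norms. This indicator differs from that of the squarefree integers at $O(N/z)$ points of $[2N]$, and these points change the sum by $O(NH^{s+1}/z)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:class} and Corollary \ref{cor:main}]
Choose an integer $B$ with $|L_j| \le BH$ on $[-H, H]^D$. The generalized von Neumann theorem \cite[Lemma 4.4 and Proposition 7.1]{GT} gives $s$ and $\delta > 0$ with the following property for large $H$. If $f_1, \dots, f_t$ are supported on $[BH]$ and bounded by one, and if $U_s(f_j) \le \delta H^{s+1}$ for some $j$, then
\[\Big|\sum_{\mathbf{n} \in \Omega \cap \Z^D}\prod_j f_j(L_j(\mathbf{n}))\Big| \le \frac{\epsilon}{t}H^D.\]
Apply Theorem \ref{thm:gowers} with $BN$ and $BH$ to the function $F_j$ attached to each $j$. Take $\mathscr{E}$ to be the set of $x$ at which some $n \mapsto F_j(x + qn)\mathbf{1}_{[BH]}(n)$, or its squarefree version, fails the bound on $U_s$. By Markov's inequality, we may arrange that $|\mathscr{E}| \le \epsilon N$. The difference in Theorem \ref{thm:main} telescopes into $t$ sums, the $j$-th of which contains the factor $F_j(d_j)$. This gives the estimate.

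For $d_j = L_j(\mathbf{n})$, take $q = 1$ and $N = H$. For any fixed $\eta > 0$, Theorem \ref{thm:gowers} provides an $x \le \eta H$ at which $U_s$ is at most $\eta H^{s+1}$. Moving $x$ to $0$ changes $U_s$ by $O(\eta H^{s+1})$, so the same argument applies.

Part (1) of the corollary is the case $t = 1$. For (2), apply that case with $H = \lfloor \eta N/q\rfloor$ for small $\eta$, and average over the $x$ in each class mod $q$. For (3), write $d = x + u$ with $x \in [N]$ and $u \in [H]$, and take $f_0(h)$ to be the sign of the sum in question. Apply the von Neumann theorem to the forms $h, u + h, \dots, u + th$, with $f_0$ attached to the first, and sum over $x$. This shows that the absolute value of the sum is small on average over $h$. In both (2) and (3), Markov's inequality finishes the proof.
\end{proof}

It remains to prove the theorem that opened the paper. Apply Theorem \ref{thm:main} to $y^2 = x^3 - x$ with $G_j = A_j \times A_j$, for which $\mu(G_j) > 0$, and with $d_j = x + u + jh$ on the region $u, h \ge 1$, $u + th \le H$. The root number is $+1$ for squarefree $d \equiv 1$ mod $8$. Sieving out squares of primes up to $z$ as above shows that, for almost all $x$, there are $\gg_t H^2$ of these progressions whose terms are all squarefree and $1$ mod $8$. So one of the squarefree progressions has Selmer groups $G_1, \dots, G_t$. As these groups are finite, the ranks are zero and the groups equal $\Sha[2^{\infty}]$. \qed

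\end{document}
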